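\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\p}{\partial}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\Large\bf FULLY LOCALIZED INTERSECTING FIVE-BRANES\\[4pt] IN 11D SUPERGRAVITY}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Five-branes of $11D$ supergravity on a holomorphic curve in $\C^2$ are governed by a non-concave equation of Monge--Amp\`ere type, written down by Fayyazuddin and Smith in 1999. This equation is solved here for every algebraic curve, with arbitrary singularities and arbitrary positive charges. The resulting space-times are supersymmetric, smooth away from the curve, and asymptotically flat far from it. They include the orthogonal intersection of two five-branes with no smearing, and five-branes on Seiberg--Witten curves. The main tools are a Schwarz lemma and new interior estimates of all orders.
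\end{abstract}

\section{Introduction}

Eleven-dimensional supergravity \cite{CJS} has two basic extended solutions, the membrane \cite{DS} and the five-brane \cite{Gu}. Parallel branes are easy to superpose, because they are governed by a harmonic function. The configurations that matter most in M Theory are however curved or intersecting. A central example is a five-brane on a holomorphic curve, which is Witten's realization of four-dimensional $\mathcal N=2$ gauge theories \cite{W}. In the intersecting solutions of \cite{PT,Ts,GKT}, each brane is smeared uniformly along the other. Finding solutions whose charge is carried by the branes alone is a long-standing problem; see \cite{Sm} for a survey and \cite{BFSW} for a recent discussion. Such solutions are called fully localized.

\medskip
Fei, Guo, and Phong \cite{FGP} proposed to look for solutions of $11D$ supergravity by reducing the field equations
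\begin{equation}\label{field}
dF=0,\qquad d\star F=\tfrac12F\wedge F,\qquad
R_{AB}=\tfrac12F^2_{AB}-\tfrac16|F|^2g_{AB}
\end{equation}
to elliptic systems, and then applying the theory of non-linear partial differential equations. They constructed a parabolic flow for warped products and proved existence and continuation theorems for it, leaving open the construction of stationary points. Our purpose is to carry out their program, by elliptic methods, for localized five-branes.

\medskip
Write $\R^{1,10}=\R^{1,3}\times\C^2\times\R^3$, with coordinates $z\in\C^2$ and $y\in\R^3$, and set $r=|y|$. Let $\omega=\frac i2g_{i\bar j}(z,y)\,dz^i\wedge d\bar z^j$ be a family of K\"ahler forms on $\C^2$, and let $H=\det g$. Fayyazuddin and Smith \cite{FS} introduced the ansatz
\begin{equation}\label{ansatz}
\begin{split}
ds^2&=H^{-1/3}\big(ds^2_{\R^{1,3}}+g_{i\bar j}\,dz^id\bar z^j\big)+\tfrac14H^{2/3}|dy|^2,\\
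F&=\tfrac12\sum_{a=1}^3\frac{\p\omega}{\p y^a}\wedge *_3dy^a
+\tfrac i8(\bar\p-\p)H\wedge dy^{123}.
\end{split}
\end{equation}
This is a warped product of the kind considered in \cite{FGP}, with $p=3$ and a non-compact internal space. We identify a real $(1,1)$-form or current $\frac i2a_{i\bar j}dz^i\wedge d\bar z^j$ with the Hermitian matrix $a$, and write $\ddb u=(u_{i\bar j})$ and $I=(\delta_{ij})$. For five-branes at $y=0$ whose charge is a closed positive $(1,1)$-current $T$ on $\C^2$, the field equations reduce to
\begin{equation}\label{FS}
\Delta_yg+\ddb(\det g)=-T\,\delta_0(y)
\end{equation}
(see Appendix B). Two orthogonal five-branes correspond to $T=q_1[z^1=0]+q_2[z^2=0]$.

\medskip
Near-horizon geometries for such configurations were studied in \cite{FS2,MN}. In the asymptotically flat case, Gomberoff, Kastor, Marolf, and Traschen \cite{GKMT} expanded (\ref{FS}) to second order in the charges. They found a finite answer for five-branes, but a divergent one for the analogous membrane system, in line with the prediction of \cite{MP} that certain intersections cannot be localized. Lunin \cite{Lu} developed a formal expansion to all orders. A localized D2/D6 intersection, for which the problem is linear, was constructed in \cite{CH}. To our knowledge, no asymptotically flat solution of (\ref{FS}) has been shown to exist for any curve other than a union of parallel lines.

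\medskip
Let $Z=\supp T\times\{0\}$, and let $\rho$ be the Euclidean distance to $Z$. Let $\gamma$ be the solution of the linearization of (\ref{FS}) at $I$, defined in (\ref{gamma}) below. Balls in $\C^2$ are denoted by $B_R(z)$, and $D$ denotes Euclidean derivatives in $(z,y)$.

\begin{theorem}\label{main}
Let $T\ne0$ be a closed positive $(1,1)$-current on $\C^2$ such that, for some constant $\Lambda$,
\begin{equation}\label{growth}
\int_{B_R(z)}\tr T\le\Lambda R^3\qquad\text{for all }z\in\C^2,\ R\ge1.
\end{equation}
Then (\ref{FS}) has a solution $g$ with the following properties.

{\rm (a)} On $(\C^2\times\R^3)\setminus Z$, $g$ is a smooth family of K\"ahler metrics with $g\ge I$. Both $g$ and $\det g$ are locally integrable across $Z$, and (\ref{FS}) holds in the sense of distributions on $\C^2\times\R^3$. The solution is radial in $y$, and invariant under every holomorphic isometry of $\C^2$ which preserves $T$.

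{\rm (b)} For $\rho\ge1$ and all $k\ge0$, we have $|D^k(g-I)|\le C_k\rho^{-2-k}$.

{\rm (c)} Suppose that (\ref{growth}) holds with $R^2$ in place of $R^3$. Then $\gamma=O(\rho^{-3})$ and $|D^k(g-I-\gamma)|\le C_k\rho^{-5-k}$ for $\rho\ge1$, and the solution is unique in the class described in \S5.
\end{theorem}

\begin{corollary}\label{cor}
Let $X$ be $\C^2$, $\C\times\C^*$ or $\C^*\times\C^*$, where $\C^*=\C/2\pi i\mathbf Z$ is a flat cylinder. Let $\Sigma_1,\dots,\Sigma_m$ be algebraic curves in $X$, and let $q_1,\dots,q_m>0$. Then (\ref{field}) has a smooth solution with eight Killing spinors on
\[
\R^{1,3}\times\Big((X\times\R^3)\setminus\bigcup_j\Sigma_j\times\{0\}\Big),
\]
which tends to the flat solution far from the curves, and whose five-brane charge is
\[
dF=-\tfrac12\sum_jq_j[\Sigma_j]\wedge\delta_0(y)\,dy^{123}.
\]
\end{corollary}

The curves may be singular and may meet in any way. The case $X=\C\times\C^*$ contains the Seiberg--Witten curves of \cite{W} for configurations without six-branes.

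\medskip
We look for $g$ in the form $g=I+\gamma+\ddb v$, which leads to the scalar equation
\begin{equation}\label{E}
\Delta_yv+\det(I+\gamma+\ddb v)=1+\tr\gamma .
\end{equation}
This equation is elliptic when $g>0$. It is neither concave nor convex, and for curves $\gamma$ is unbounded however small the charges are. Smoothness of the solution rests on the following local estimate.

\begin{theorem}\label{interior}
Let $\Omega=B\times Y$, where $B\subset\C^2$ is a ball and $Y\subset\R^3$ is a ball or a spherical shell centered at $0$. Let $\gamma$ be any smooth family of closed real $(1,1)$-forms and let $v$ be a smooth solution of (\ref{E}) on $\Omega$, both radial in $y$. Assume that
\[
I+\gamma+\ddb v\ge I,\qquad |v|\le Mr^{-5/4}.
\]
If $Y$ is a ball, assume also that $\Delta_y\gamma+\ddb\tr\gamma=0$. Then for each $k$ and each $\Omega'\Subset\Omega$, the norm $\|v\|_{C^k(\Omega')}$ is bounded in terms of $k,\Omega,\Omega',M$ and the suprema of finitely many derivatives of $\gamma$.
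\end{theorem}

The proofs have three main ingredients. The first is a differential inequality (Lemma \ref{key}), which yields both the lower bound $g\ge I$ and the second order estimate. It combines the Bochner formula behind Yau's Schwarz lemma \cite{Y} with a formal partial Legendre transform, an idea used by Streets and Warren \cite{SW} for another non-concave Monge--Amp\`ere equation; see also \cite{Co}. The second is a $C^0$ estimate. Once $g\ge I$, the non-linear term is the Monge--Amp\`ere measure of a plurisubharmonic function, and its local mass on the slice at distance $r$ is $O(r^{-5/2})$. This is locally integrable in three transverse dimensions. The third, and most delicate, is a gradient estimate along $\{y=0\}$ away from the branes (Lemma \ref{axis}). It shows that the singularities do not spread along this set.

\medskip
We do not determine the geometry in the limit $\rho\to0$, and we do not treat branes placed at several different points of $\R^3$.

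\section{Reduction to a Scalar Equation}

We set $\Delta_z=\sum\p_i\p_{\bar i}$ and $\Delta=\Delta_y+\Delta_z$. Indices $a,b$ refer to $y$. We fix a smooth radial probability density $\eta_1$ supported in the unit ball of $\C^2$, and denote by $\eta_R$ its rescaling to radius $R$. The standard results that we quote are listed as (A1)--(A5) in Appendix A.

\subsection{The linearized solution}

Let $G=c\,(4|z|^2+|y|^2)^{-5/2}$ be the solution of $\Delta G=-\delta_0$. It satisfies $\int_{\C^2}G\,dz=1/(4\pi r)$. Define
\begin{equation}\label{gamma}
\gamma=G*\big(T\,\delta_0(y)\big).
\end{equation}
For $0<\e\le1$, let $\kappa_\e(y)=\e^{-3}\kappa_1(y/\e)$, where $\kappa_1$ is a smooth radial probability density supported in $\{1\le r\le2\}$. Put $\gamma^\e=\gamma*(\eta_\e\kappa_\e)$ and $\gamma^0=\gamma$.

\begin{lemma}\label{linear}
The forms $\gamma^\e$ are closed in $z$, non-negative, and radial in $y$. For all $R>0$,
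\begin{gather}
\int_{B_R(z)}\tr\gamma^\e\,dz\le\frac{\Lambda(1+R)R^2}{r},\qquad
\tr\gamma^\e\le\frac{C\Lambda(1+r)}{r^3},\label{lin1}\\
|D^k\gamma^\e|\le C_k\Lambda(1+\rho)\rho^{-3-k}\qquad\text{where }\rho>6\e,\label{lin2}
\end{gather}
with absolute constants. For fixed $\e>0$, all derivatives of $\gamma^\e$ are bounded, and
\begin{equation}\label{lin3}
\Delta\gamma^\e=-(T*\eta_\e)\,\kappa_\e\le0 .
\end{equation}
Under the hypothesis of Theorem \ref{main}(c), the factors $1+R$, $1+r$, $1+\rho$ may be omitted.
\end{lemma}

\pf By (\ref{growth}) and (A2), the mass of $T$ on any ball of radius $R>0$ is at most $\Lambda(1+R)R^2$. Summing over the radii $2^j\rho$, $j\ge0$, shows that (\ref{gamma}) converges and gives (\ref{lin2}). The first inequality in (\ref{lin1}) follows from $\int G\,dz=1/(4\pi r)$ and $\kappa_\e*r^{-1}\le r^{-1}$. The second follows from (\ref{lin2}) when $r>6\e$. When $r\le6\e$, we have
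\[
|D^k\gamma^\e|\le C_k\e^{-7-k}\int_{|y'|\le8\e}\frac{\Lambda\e^2}{|y'|}\,dy'\le C_k\Lambda\e^{-3-k}.
\]
The remaining assertions are immediate. \qed

A closed $(1,1)$-form satisfies $\ddb\tr\gamma=\Delta_z\gamma$. Hence if $v$ solves (\ref{E}) and $g=I+\gamma+\ddb v$, then
\begin{equation}\label{source}
\Delta_yg+\ddb H=\Delta\gamma .
\end{equation}
Since $\det(I+a)=1+\tr a+\det a$, equation (\ref{E}) can also be written as
\begin{equation}\label{E2}
\Delta v=-\det(g-I).
\end{equation}
For $R_0\ge1$, the substitution $g\mapsto g(R_0z,R_0y)$ preserves the form of (\ref{FS}) and replaces $\Lambda$ by $R_0^{-2}\Lambda$. We may therefore assume that $\Lambda$ is smaller than any given absolute constant.

\subsection{A differential inequality}

Locally we can write $g=\ddb K$, and (\ref{source}) becomes
\begin{equation}\label{K}
\Delta_yK+H=\sigma,\qquad H=\det K_{i\bar j},\qquad \ddb\sigma=\Delta\gamma .
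\end{equation}
The linearized operator is
\[
L=\Delta_y+\A,\qquad \A=\A_g=Hg^{i\bar j}\p_i\p_{\bar j}.
\]
The coefficients of $\A$ form the cofactor matrix of $g$. They are linear in $g$ and have the same eigenvalues as $g$. Because $g$ is K\"ahler, $\A$ is formally self-adjoint for Lebesgue measure. If $g\ge I$, then $H\ge1$ and $\tr g\le2H$. We write $|\p\psi|_g^2=g^{i\bar j}\psi_i\psi_{\bar j}$.

\begin{lemma}\label{key}
Let $K$ be a smooth solution of (\ref{K}) with $g>0$. Fix an index $a$, a number $\tau\in\{0,1\}$, and a real linear function $l(z)$. Set $\psi=\tau K_a+l$ and $V=g^{i\bar j}\psi_{\bar j}\p_i$. Then, with no summation on $a$,
\[
L\big(|\p\psi|_g^2-\tau K_{aa}\big)\ge-\tau\sigma_{aa}+2\tau\re(V\sigma_a)-\sigma_{i\bar j}V^i\overline{V^j}.
\]
\end{lemma}

\pf Let $\Delta_g=g^{i\bar j}\p_i\p_{\bar j}$. On each slice $y=$ const, the Bochner formula gives
\[
\Delta_g|\p\psi|^2_g\ge|\ddb\psi|_g^2+2\re V(\Delta_g\psi)+\mathrm{Ric}(V,\bar V).
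\]
Here $\ddb\psi=\tau\p_ag$ and $H\Delta_g\psi=\tau H_a=\tau\sigma_a-\Delta_y\psi$. Also $\mathrm{Ric}=-\ddb\log H$ and $\ddb H=\ddb\sigma-\Delta_yg$. Therefore
\begin{align*}
H\,V(\Delta_g\psi)&=\tau V\sigma_a-V\Delta_y\psi-\tau H^{-1}H_a\,VH,\\
H\,\mathrm{Ric}(V,\bar V)&=(\Delta_yg)(V,\bar V)-\sigma_{i\bar j}V^i\overline{V^j}+H^{-1}|VH|^2 .
\end{align*}
Next, $|\p\psi|_g^2\ge2\re W\psi-g(W,\bar W)$ for every constant vector $W$ of type $(1,0)$, with equality at a point where $W=V$. Hence
\[
\Delta_y|\p\psi|_g^2\ge2\re V\Delta_y\psi-(\Delta_yg)(V,\bar V).
\]
Finally, differentiating (\ref{K}) twice gives
\[
LK_{aa}=\sigma_{aa}+H|\p_ag|_g^2-H^{-1}H_a^2 .
\]
Combining these relations, we find that the left side of the asserted inequality exceeds the right side by at least $H^{-1}|VH-\tau H_a|^2$. \qed

We record two consequences. Taking $\tau=0$, we obtain for every constant $(1,0)$-form $\zeta$
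\begin{equation}\label{schwarz}
L|\zeta|_g^2\ge-\sigma_{i\bar j}V^i\overline{V^j},\qquad V^i=g^{i\bar j}\overline{\zeta_j}.
\end{equation}
For constant $(1,0)$-forms $\beta=(\beta_1,\beta_2,\beta_3)$, put
\[
S_\beta=H+\sum_a|\p K_a-\beta_a|_g^2=\sigma+\sum_a\big(|\p K_a-\beta_a|_g^2-K_{aa}\big).
\]
If $g\ge I$, the Euclidean lengths of the corresponding vectors $V$ satisfy $|V|^2\le S_\beta$, and $|L\sigma|\le C|D^2\sigma|H$. Taking $\tau=1$ and summing over $a$, we obtain
\begin{equation}\label{LS}
LS_\beta\ge-C|D^2\sigma|\,S_\beta .
\end{equation}

\section{Interior Estimates}

This section is devoted to the proof of Theorem \ref{interior}. Throughout, $K$ is a smooth solution of (\ref{K}) with $g\ge I$. The first two lemmas use no symmetry.

\subsection{The second order estimate}

\begin{lemma}\label{second}
On compact subsets of the domain, $S=S_0$ is bounded in terms of $\sup|D_yK|$ and $\|\sigma\|_{C^2}$.
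\end{lemma}

\pf Let $\tilde L=H^{-1}L$ and $|\nabla f|^2=H^{-1}|D_yf|^2+|\p f|_g^2$. Since $g\ge I$, any fixed cut-off function $\chi$ satisfies $|\nabla\chi|+|\tilde L\chi|\le C$. Put $N=\sum_a|\nabla K_a|^2$. From $\sum K_{ab}^2\ge\frac13(H-\sigma)^2$ and $LK_a=\sigma_a$, we get
\[
N\ge\tfrac13S-C,\qquad \tilde L|D_yK|^2\ge2N-C .
\]
Let $c=(1+8\sup|D_yK|^2)^{-1}$, and consider a maximum point of $\log S+2\log\chi+c|D_yK|^2$. The gradient vanishes there, so
\[
|\nabla\log S|^2\le C\chi^{-2}+8c^2|D_yK|^2N\le C\chi^{-2}+cN.
\]
By (\ref{LS}), at the same point,
\[
0\ge-|\nabla\log S|^2-C\chi^{-2}+2cN\ge cN-C\chi^{-2}.
\]
Thus $\chi^2S\le C$ at that point, and hence everywhere. \qed

\subsection{The higher order estimates}

A bound for $S$ bounds the pair $\mathcal U=(g,\ (\p K_a)_{a})$ and makes $L$ uniformly elliptic.

\begin{lemma}\label{higher}
On compact subsets of the domain, each derivative of $\mathcal U$ is bounded in terms of $\sup S$ and finitely many derivatives of $\sigma$.
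\end{lemma}

\pf Differentiating (\ref{K}) twice gives a system of the form
\begin{equation}\label{system}
L\,\mathcal U=Dg*Dg+D^2\sigma ,
\end{equation}
where $*$ is bilinear with constant coefficients. By linear elliptic theory, it suffices to bound $D\mathcal U$.

Suppose that the product of $|D\mathcal U|$ with the distance to the boundary of a fixed ball is unbounded along a sequence of solutions with the given bounds. Rescale at a maximum point $x_0$ of this product by $K\mapsto s^{-2}K(x_0+sx)$, where $s=|D\mathcal U(x_0)|^{-1}$. We obtain solutions on balls exhausting $\R^7$, with the same bounds on $\mathcal U$, and with $|D\mathcal U|\le2$, $|D\mathcal U(0)|=1$ and $D^2\sigma\to0$. By (\ref{system}), a subsequence of the $\mathcal U$ converges in $C^2_{\rm loc}$ to a non-constant pair $(g,b)$. By (\ref{schwarz}) and (\ref{LS}), all the functions
\[
|\zeta|_g^2,\qquad S_\beta=\det g+\sum_a|b_a-\beta_a|_g^2
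\]
are bounded subsolutions of the limiting operator on $\R^7$.

If $f$ is such a subsolution, then (A5) applied to $\sup f-f$ shows that $f(R\,\cdot)\to\sup f$ in measure on the unit ball as $R\to\infty$. By polarization, $g(R\,\cdot)$ converges in measure to a constant matrix $g_\infty$, and $g^{-1}\le g_\infty^{-1}$ everywhere. Considering $S_\beta-S_0$, we see in the same way that $b(R\,\cdot)$ converges in measure to a constant $b_\infty$. It follows that $\sup S_{b_\infty}=\det g_\infty$. But $S_{b_\infty}\ge\det g\ge\det g_\infty$. Hence $g=g_\infty$ and $b=b_\infty$ identically, which is a contradiction. \qed

\subsection{The gradient estimate at $y=0$}

\begin{lemma}\label{axis}
Let $K$ be smooth on $B\times\{r<r_0\}$ and radial in $y$, with $\sigma=0$ and $|K|\le Mr^{-5/4}$. For each $B'\Subset B$ there are $r_1>0$ and $C$, depending only on $B,B',r_0,M$, such that $|K|+|K_r|\le C$ on $B'\times\{r\le r_1\}$.
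\end{lemma}

\pf We shrink $B$ and $r_0$ finitely many times without changing notation, always keeping $B'\Subset B$. We may assume $r_0<1/10$.

\medskip
\noindent{\it Step 1: $K$ is bounded.} The equation gives
\begin{equation}\label{Kr}
-K_r(z,r)=r^{-2}\int_0^rs^2H(z,s)\,ds .
\end{equation}
Thus $K$ decreases in $r$, and is bounded below. By (A1), $\int_BH\,dz\le Cr^{-5/2}$. Integrating (\ref{Kr}) gives $\int_B|K|\,dz\le Cr^{-1/2}$, and the mean value inequality in $z$ gives $|K|\le Cr^{-1/2}$. Repeating the argument, we get $\int_BH\,dz\le Cr^{-1}$ and then $|K|\le C$. In particular, $\int_B\tr g\,dz\le C$.

\medskip
\noindent{\it Step 2: an energy inequality.} Let $\xi=-rK_r\ge0$. Then
\begin{equation}\label{xi}
r^2H=\xi+r\xi_r,\qquad \xi_{rr}-\frac2{r^2}\,\xi+\A\xi=0,
\end{equation}
where the second equation follows from the first and $\A\xi=-rH_r$. Since $r\xi$ increases in $r$,
\begin{equation}\label{drop}
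\xi(z,r)\le2\big(K(z,r)-K(z,r')\big)\qquad\text{for }r'\ge2r.
\end{equation}
So $\xi\le C$. Set
\[
e=\xi_r^2+r^{-2}\xi^2+|\p\xi|^2,\qquad
E_k=\int_0^{r_0}\!\!\int_Be\,|\log r|^k\,dz\,\frac{dr}r ,
\]
where $|\p\xi|$ is the Euclidean norm. Note that $r^2H^2\le2e$.

Let $\chi(z)$ be a cut-off function, and let $\varpi(r)$ be $r^{-1}|\log r|^k$ times a cut-off function equal to $1$ near $r=0$. Multiply the second equation in (\ref{xi}) by $\chi\varpi\xi$ and integrate in $dz\,dr$. There are no boundary terms, since $\xi=O(r^2)$ by smoothness. We obtain
\[
\iint\chi\Big(\varpi\xi_r^2+\Big(\frac{2\varpi}{r^2}-\frac{\varpi''}2\Big)\xi^2+\varpi H|\p\xi|_g^2\Big)
=\frac12\iint\varpi\,\xi^2\A\chi .
\]
We have $H|\p\xi|^2_g\ge|\p\xi|^2$. Also $\varpi''=(2+o(1))\varpi/r^2$ as $r\to0$, so the coefficient of $\xi^2$ on the left is at least $\varpi/(2r^2)-C$. Therefore, with a slightly larger domain on the right,
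\begin{equation}\label{energy}
E_k\le C+C\iint\xi^2\,\tr g\;|\log r|^k\,dz\,\frac{dr}r .
\end{equation}
By Step 1, this gives $E_{-2}\le C$.

\medskip
\noindent{\it Step 3: a logarithmic gain.} Fix a small $r$, and put $\ell=|\log r|$. The function $K(\cdot,r)$ is bounded and plurisubharmonic. By (A2), $s^{-2}\int_{B_s(z)}\tr g$ increases in $s$, and its integral against $ds/s$ up to a fixed radius is bounded. Hence
\[
\int_{B_r(z)}\tr g\le Cr^2\ell^{-1}.
\]
Let $Q=\min(\tr g,\ \ell^{1/3}r^{-2})$. Then $\|Q\|_{L^2(B_r(z))}\le C\ell^{-1/3}$. The Sobolev inequality in real dimension four gives
\[
\int_{B_r(z)}\xi^2Q\le C\ell^{-1/3}\|\xi\|^2_{L^4(B_r(z))}\le C\ell^{-1/3}\int_{B_r(z)}e .
\]
At points where $\tr g>Q$, the boundedness of $\xi$ gives
\[
\xi^2\tr g\le C\ell^{-1/3}r^2(\tr g)^2\le C\ell^{-1/3}e .
\]
Summing over a cover by balls of radius $r$ with bounded overlap, we find $\int\xi^2\tr g\,dz\le C\ell^{-1/3}\int e\,dz$, again with a larger domain on the right. Thus (\ref{energy}) becomes $E_k\le C+CE_{k-1/3}$. After finitely many steps we reach
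\begin{equation}\label{E6}
E_6\le C.
\end{equation}

\noindent{\it Step 4: $\xi$ is uniformly small.} By (\ref{E6}), for small $r$ there is $r'\in[2r,4r]$ with $\|H(\cdot,r')\|_{L^2(B)}\le Cr^{-1}\ell^{-3}$. The function
\[
w=K(\cdot,r)-K(\cdot,r')=\int_r^{r'}\xi\,\frac{ds}s
\]
is bounded, and satisfies $\|w\|_{L^2(B)}\le Cr\ell^{-3}$. Let $z_0$ lie in a slightly smaller ball. Choose $A$, independent of $r$ and $z_0$, so large that
\[
U=\{z\in B:\ w>\ell^{-1}+A|z-z_0|^2\}
\]
is relatively compact in $B$. Then $\int_UH(\cdot,r')\le\ell\int_BwH(\cdot,r')\le C\ell^{-5}$.

Let $\Phi=(1+A)^2\ell^2H(\cdot,r')\mathbf 1_U$. Then $\int\Phi\le C\ell^{-3}$ and $\int\Phi^2\le Cr^{-2}$. Separating the cases $\Phi\le r^{-4}$ and $\Phi>r^{-4}$, we find
\[
\int_B\Phi\log^3(2+\Phi)\le C\int_B(\ell^3\Phi+r^2\Phi^2)\le C.
\]
By Ko\l odziej's theorem (A3), there is a continuous plurisubharmonic function $\phi$ on $B$ with $\det\phi_{i\bar j}=\Phi$ and $-C\le\phi\le0$.

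Since $g\ge I$, we have $\det(g+AI)\le(1+A)^2H$. So on $U$ the Monge--Amp\`ere measure of $K(\cdot,r)+\ell^{-1}\phi$ dominates that of $K(\cdot,r')+A|z-z_0|^2+\ell^{-1}$. The first function is at most the second on $\p U$, and hence in $U$, by (A4). Whether or not $z_0\in U$, we conclude that $w(z_0)\le C\ell^{-1}$. By (\ref{drop}),
\begin{equation}\label{small}
\xi\le C|\log r|^{-1}.
\end{equation}

\noindent{\it Step 5: conclusion.} Fix $d>0$ such that $B_d(z_0)\Subset B$ for all $z_0\in B'$. By (\ref{small}), we can choose $r_1$ so that $\xi\le d^2/4$ for $r\le r_1$. Let $A'=d^2/(4r_1)$, and consider
\[
\xi-\tfrac14|z-z_0|^2-A'r\qquad\text{on }\overline{B_d(z_0)}\times[0,r_1].
\]
This function is non-positive on the boundary. At a positive interior maximum we would have $\xi_{rr}\le0$ and $r\xi_r=A'r<\xi$. Then $H<2\xi/r^2$, and
\[
\A\xi\le\tfrac14\tr g\le\tfrac12H<\xi/r^2 .
\]
This contradicts (\ref{xi}). Hence $\xi(z_0,r)\le A'r$, that is, $|K_r|\le A'$. \qed

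\noindent{\it Proof of Theorem \ref{interior}.} Shrink $B$ slightly and apply a linear solution operator for $\ddb$ on each slice. This gives a function $K^\circ$, radial in $y$ and with controlled derivatives, such that $\ddb K^\circ=I+\gamma$. Then $K=K^\circ+v$ satisfies (\ref{K}), and $\sigma=\Delta_yK^\circ+1+\tr\gamma$ has controlled derivatives.

On a shell, $K$ is bounded and $(rK)_{rr}=r(\sigma-H)\le C$. So $K_r$ is bounded on compact subsets. If $Y$ is a ball, the hypothesis says that $\sigma$ is pluriharmonic in $z$. So is the smooth radial solution $h$ of $\Delta_yh=\sigma$, $h(z,0)=0$. Lemma \ref{axis} applied to $K-h$ then bounds $K$ and $K_r$ near $y=0$.

In both cases, Lemmas \ref{second} and \ref{higher} bound all derivatives of $g$ on compact subsets. The bounds for $v$ follow from (\ref{E2}). \qed

\section{Existence of the Solution}

Fix $0<\e\le1/50$. We first solve (\ref{E}) with $\gamma$ replaced by $t\gamma^\e$, for $0\le t\le1$:
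\begin{equation}\label{Et}
\Delta v+\det(t\gamma^\e+\ddb v)=0,\qquad g=I+t\gamma^\e+\ddb v\ge\tfrac12I .
\end{equation}

\subsection{The linear theory and the lower bound for the metric}

Let $\langle r\rangle=(1+r^2)^{1/2}$. Let $\mathcal X^{k}_\delta$ be the Banach space of functions on $\C^2\times\R^3$ which are radial in $y$ and for which
\[
\sup_{x=(z,y)}\ \langle r\rangle^{\delta}\,\big\|f\big(x+\tfrac14\langle r\rangle\,\cdot\,\big)\big\|_{C^{k,1/2}}
\]
is finite, the H\"older norm being taken on the unit ball of $\R^7$. By Lemma \ref{linear}, the left side of the equation in (\ref{Et}) defines a quadratic map $\R\times\mathcal X^2_{1/2}\to\mathcal X^0_{5/2}$. Solutions of (\ref{Et}) in $\mathcal X^2_{1/2}$ are smooth, by elliptic regularity.

\begin{lemma}\label{lower}
Let $v\in\mathcal X^2_{1/2}$ solve (\ref{Et}). Then the following hold.

{\rm (a)} $L:\mathcal X^2_{1/2}\to\mathcal X^0_{5/2}$ is invertible, and $\|L^{-1}\|$ is bounded in terms of $\e$ and $\|v\|$.

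{\rm (b)} $v$ is the only solution of (\ref{Et}) in $\mathcal X^2_{1/2}$.

{\rm (c)} $g\ge I$, and $v=G*\det(g-I)\ge0$.
\end{lemma}

\pf We first note a maximum principle. If $f$ is bounded, $Lf\ge0$, and $\limsup_{r\to\infty}\sup_zf\le0$, then $f\le0$. To see this, choose $C$ with $6C\ge\sup\tr g$, and apply the usual maximum principle to $f-\tau(|z|^2+C(R^2-r^2))$ on $\{r\le R\}$. Then let $\tau\to0$ and $R\to\infty$.

On functions of $y$ alone, $L$ acts as $\Delta_y$. Thus $L\langle r\rangle^{-1/2}\le-\frac14\langle r\rangle^{-5/2}$. Part (a) follows from this barrier and the rescaled Schauder estimates, by solving Dirichlet problems on an exhaustion by balls. The difference of two solutions is annihilated by $\Delta_y+\A_{\bar g}$, where $\bar g$ is the average of the two metrics. This gives (b).

By (\ref{lin3}) and (\ref{schwarz}), $L|\zeta|_g^2\ge0$ for every constant $\zeta$. Since $g\to I$ uniformly as $r\to\infty$, the maximum principle gives $g\ge I$. Finally, $v-G*\det(g-I)$ is bounded, is annihilated by $\Delta$, and tends to $0$ as $r\to\infty$. Hence it vanishes. \qed

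\subsection{The $C^0$ estimate}

Put
\[
\theta(r)=r^{-5/4}+r^{-1/2},\qquad R(r)=\max(1,r^{1/2}).
\]

\begin{lemma}\label{C0}
Let $v\in\mathcal X^2_{1/2}$ solve (\ref{Et}), and let $A=\sup v/\theta$. Then, with $R=R(r)$ and absolute constants,
\begin{gather}
\int_{B_R(z)}\det(g-I)\,dz\le C(A+\Lambda)^2\theta^2,\label{mass}\\
v*\eta_R\le C(A+\Lambda)^2r^{-1/2},\label{mean}\\
A\le C\Lambda+C(A+\Lambda)^2.\label{boot}
\end{gather}
\end{lemma}

\pf Fix $y\ne0$, and choose a function $p$ on $\C^2$ with $\ddb p=t\gamma^\e(\cdot,y)$. We claim that
\begin{equation}\label{p}
0\le p*\eta_R-p\le C\Lambda\theta,\qquad \ddb(p*\eta_R)\le C\Lambda\theta R^{-2}I .
\end{equation}
For $r\ge1$, this follows from $\tr\gamma^\e\le C\Lambda r^{-2}$. For $r\le1$ we have $R=1$. The second inequality then follows from (\ref{lin1}), while (A2) and (\ref{lin1}) give
\[
p*\eta_1-p\le C\Lambda\Big(\int_0^r\frac{s\,ds}{r^3}+\int_r^1\frac{ds}{rs}\Big)\le\frac{C\Lambda}{r}\log\frac2r\le C\Lambda\theta .
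\]

By Lemma \ref{lower}, $u=p+v$ is plurisubharmonic. With the constant of (\ref{p}), the function
\[
u-p*\eta_R+C\Lambda\theta R^{-2}|z-z_0|^2
\]
has complex Hessian at least $\ddb u=g-I$. Its absolute value on $B_{2R}(z_0)$ is at most $C(A+\Lambda)\theta$. So (\ref{mass}) follows from (A1).

Since $\theta^2R^{-4}\le Cr^{-5/2}$, a covering argument shows that on the slice over any $y'$, with $r'=|y'|$, the average of $\det(g-I)$ over a ball of radius at least $R(r')/2$ is at most $C(A+\Lambda)^2r'^{-5/2}$. Now
\[
(v*\eta_{R(r)})(\cdot,y)=\int_{\R^3}G(\cdot,y-y')*\eta_{R(r)}*\det(g-I)(\cdot,y')\,dy' ,
\]
where the convolutions are in $z$. If $r'\le2\max(1,r)$, then $R(r)\ge R(r')/2$, and the bound on averages applies to the convolution with $\eta_{R(r)}$. Otherwise $|y-y'|\ge r'/2\ge R(r')/2$. In that case we use the fact that $G(\cdot,y-y')$ is dominated by a sum of averaging kernels on balls of radii $2^j|y-y'|$, $j\ge0$, with total weight $C/|y-y'|$. Altogether,
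\[
v*\eta_{R}\le C(A+\Lambda)^2\int_{\R^3}\frac{|y'|^{-5/2}}{|y-y'|}\,dy'=C(A+\Lambda)^2r^{-1/2}.
\]
This is (\ref{mean}). Finally, $u\le u*\eta_R$ and (\ref{p}) give $v\le v*\eta_R+C\Lambda\theta$, which implies (\ref{boot}). \qed

Consider a continuous path $v_t\in\mathcal X^2_{1/2}$, $0\le t\le t_1$, of solutions of (\ref{Et}) with $v_0=0$. The quantity $A$ is continuous in $t$ and vanishes at $t=0$. As we have arranged that $\Lambda$ is small, (\ref{boot}) implies
\begin{equation}\label{vbound}
0\le v_t\le C\Lambda\theta
\end{equation}
along the whole path, with an absolute constant $C$.

\subsection{Estimates away from the branes}

\begin{lemma}\label{far}
Let $\rho_0>0$ and $\e\le\rho_0/50$. Then along any such path,
\[
|D^kv_t|\le C(k,\rho_0)\,\rho^{-1/2-k}\qquad\text{on }\{\rho\ge\rho_0\}.
\]
Under the hypothesis of Theorem \ref{main}(c), the exponent $-1/2-k$ may be replaced by $-3-k$.
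\end{lemma}

\pf Let $s=\rho(z_0,y_0)\ge\rho_0$, and set
\[
\hat v(z,y)=s^{-2}v_t(z_0+sz,sy),\qquad \hat\gamma(z,y)=t\gamma^\e(z_0+sz,sy).
\]
These satisfy (\ref{E}). Let $\Omega=B_{1/2}(0)\times\{r<1/2\}$ if $|y_0|\le s/4$, and $\Omega=B_{1/2}(0)\times\{1/8<r<2\}$ otherwise. In the original coordinates, $\rho>s/8$ on $\Omega$. So $\Delta\hat\gamma=0$ on $\Omega$, all derivatives of $\hat\gamma$ are $O(s^{-2})$, and $|\hat v|\le Cs^{-5/2}r^{-5/4}$. Theorem \ref{interior} bounds all derivatives of $\hat v$ on compact subsets of $\Omega$.

We may now regard (\ref{E}) as the linear equation
\[
(\Delta_y+\A_{\bar g})\hat v=-\det\hat\gamma,\qquad \bar g=I+\hat\gamma+\tfrac12\ddb\hat v\ge I,
\]
whose coefficients are controlled. Interior estimates give
\begin{equation}\label{schauder}
|D^k\hat v|(0,y_0/s)\le C\|\hat v\|_{L^1(\Omega)}+C\|\det\hat\gamma\|_{C^k(\Omega)}\le Cs^{-5/2},
\end{equation}
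which is the first assertion.

Under the hypothesis of (c), repeat the proof of (\ref{mass}) with an arbitrary $R\ge\max(1,r)$. The two bounds in (\ref{p}) become $Cr^{-1}\log(2R/r)$ and $Cr^{-1}R^{-2}I$. Hence
\[
\int_{B_R(z_0)\times\{r\le R\}}\det(g-I)\le C\int_{r\le R}\Big(\theta^2+r^{-2}\log^2\frac{2R}r\Big)dy\le CR^2
\]
for all $R\ge1$. Inserting this in $v_t=G*\det(g-I)$ and summing over the radii $2^js$, we obtain $\|\hat v\|_{L^1(\Omega)}\le Cs^{-5}$. All derivatives of $\det\hat\gamma$ are now $O(s^{-6})$. So (\ref{schauder}) improves to $Cs^{-5}$. \qed

\subsection{Passage to the limit}

\noindent{\it Proof of Theorem \ref{main}, except for uniqueness.} Fix $\e$. On $\{r\ge1\}$ we have $\rho\ge r$, so Lemma \ref{far} gives $|D^kv_t|\le C_kr^{-1/2-k}$. On $\{r\le2\}$ we apply Theorem \ref{interior}, with $B$ any unit ball, once with $Y=\{r<\e\}$ and once with $Y=\{\e/2<r<3\}$. This is permitted because $\Delta\gamma^\e=0$ for $r<\e$. Together these estimates bound $v_t$ in $\mathcal X^2_{1/2}$, independently of $t$. By Lemma \ref{lower} and the implicit function theorem, every path of solutions extends by a fixed amount in $t$. Thus (\ref{Et}) has a solution $v^\e$ at $t=1$. By Lemma \ref{lower}(b), it has all the symmetries listed in Theorem \ref{main}(a).

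By Lemma \ref{far}, along a sequence $\e\to0$ the functions $v^\e$ converge smoothly on compact subsets of $(\C^2\times\R^3)\setminus Z$. The limit $v$ solves (\ref{E}), and $g=I+\gamma+\ddb v\ge I$. The decay estimates in (b) and (c) follow from Lemmas \ref{linear} and \ref{far}.

It remains to identify the source. For $r\le1$, (\ref{lin1}), (\ref{mass}) and (\ref{vbound}) give
\[
\int_{B_1(z)}(\tr g^\e+\det g^\e)\,dz\le Cr^{-5/2},
\]
uniformly in $\e$. The right side is integrable near $0\in\R^3$. Hence $g^\e\to g$ and $\det g^\e\to\det g$ in $L^1_{\rm loc}(\C^2\times\R^3)$. We may therefore pass to the limit in
\[
\Delta_yg^\e+\ddb\det g^\e=-(T*\eta_\e)\kappa_\e,
\]
and obtain (\ref{FS}). \qed

\noindent{\it Proof of Corollary \ref{cor}.} Let $T$ be the lift of $\sum q_j[\Sigma_j]$ to $\C^2$. The area of a holomorphic curve is the sum of the areas of its two coordinate projections, counted with multiplicity. In a polydisc of radius $R\ge1$, a line parallel to a coordinate axis and not contained in the lifted curve meets it in at most $CR$ points. When $X=\C^2$, it meets it in at most $C$ points. So (\ref{growth}) holds, with $R^2$ when $X=\C^2$. The solution given by Theorem \ref{main} is invariant under the deck translations, and descends to $X$. The conclusion follows from Appendix B. \qed

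\section{Uniqueness}

Assume that (\ref{growth}) holds with $R^2$. The uniqueness in Theorem \ref{main}(c) refers to the class of $g=I+\gamma+\ddb v$, where $v$ is a smooth solution of (\ref{E}) on $\{y\ne0\}$, not necessarily radial, such that

\medskip
(i) $g\ge I$, and $g$ is bounded on $\{r\ge r_*\}$ for each $r_*>0$;

(ii) $|v|\le C\theta$, and $r\sup_z\int_{B_1(z)}|v|\to0$ as $y\to0$.

\medskip\noindent
The solution constructed above belongs to this class, by (\ref{mean}), (\ref{vbound}) and Lemma \ref{far}.

Let $v$ and $v'$ be two such solutions, and let $\bar g=\frac12(g+g')$. For $\tau>0$, the function $w=(v'-v-\tau)_+$ is a weak subsolution of $\Delta_y+\A_{\bar g}$ on $\{y\ne0\}$. It vanishes for $r\ge r_\tau$, for some $r_\tau$. For $R\ge1$, put
\[
\chi=(1+|z|^2/R^2)^{-3},\qquad P(y)=\int_{\C^2}\chi w\,dz .
\]
Since $|\ddb\chi|\le CR^{-2}\chi$, we have
\[
\Delta_yP\ge-CR^{-2}\int\chi w\,\tr\bar g\,dz\qquad\text{on }\R^3\setminus\{0\}.
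\]
By Lemma \ref{linear}, (ii), and an integration by parts, $\int\chi\tr(\bar g-I)\,dz\le CR^2\theta$. We use this for $r<r_*\le1$, and (i) for $r\ge r_*$. The result is
\[
\Delta_yP\ge-C(r_*)R^{-2}P-C\theta^2\,\mathbf 1_{\{r<r_*\}} .
\]
As $P=o(1/r)$, this inequality holds across $y=0$. Test it against a fixed non-negative, compactly supported function whose Laplacian is $-1$ on $\{r\le r_\tau\}$. We obtain
\[
\int P\,dy\le C(r_*,\tau)R^{-2}\int P\,dy+C(\tau)\,r_*^{1/2}.
\]
Letting $R\to\infty$ and then $r_*\to0$, we find $w=0$. Since $\tau$ is arbitrary, $v'\le v$, and by symmetry $v'=v$. The proof of Theorem \ref{main} is complete. \qed

\appendix

\section{Results used from the literature}

All balls in (A1)--(A4) lie in $\C^2$. For continuous plurisubharmonic functions, $\det u_{i\bar j}$ is understood as a measure in the sense of Bedford and Taylor.

\medskip\noindent
(A1) {\it The Chern--Levine--Nirenberg inequality} \cite[Ch.~III]{De}. If $u$ is smooth and plurisubharmonic on $B_{2R}$, then $\int_{B_R}\det u_{i\bar j}\le C\sup_{B_{2R}}|u|^2$, where $C$ is an absolute constant.

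\medskip\noindent
(A2) {\it The formulas of Lelong and Jensen} \cite[Ch.~III]{De}. If $T$ is a closed positive $(1,1)$-current, then $s^{-2}\int_{B_s(z)}\tr T$ is non-decreasing in $s$. If $u$ is smooth, its mean over $\p B_R(z)$ equals $u(z)+c\int_0^Rs^{-3}\int_{B_s(z)}\Delta_zu\,ds$, where $c>0$ is an absolute constant.

\medskip\noindent
(A3) {\it Ko\l odziej's theorem} \cite{Ko}. If $\Phi\ge0$ and $\int_B\Phi\log^3(2+\Phi)\le M$, then $\det\phi_{i\bar j}=\Phi$ has a plurisubharmonic solution $\phi\in C(\bar B)$ which vanishes on $\p B$ and satisfies $|\phi|\le C(B,M)$.

\medskip\noindent
(A4) {\it The comparison principle} \cite{BT}. Let $u,u'\in C(\bar U)$ be plurisubharmonic on a bounded open set $U$. If $\det u_{i\bar j}\ge\det u'_{i\bar j}$ in $U$ and $u\le u'$ on $\p U$, then $u\le u'$ in $U$.

\medskip\noindent
(A5) {\it The weak Harnack inequality} \cite[Theorem 9.22]{GT}. Let $f\ge0$ be a supersolution, on a ball in $\R^n$, of a uniformly elliptic operator with no lower order terms. Then the mean of $f^q$ over the concentric ball of half the radius is at most $C$ times its infimum there. The constants $q>0$ and $C$ depend only on $n$ and the ellipticity.

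\section{The eleven-dimensional fields}

We use the conventions of \cite{FGP}, in which $F^2_{AB}=\frac1{3!}F_{ACDE}F_B{}^{CDE}$ and $|F|^2=\frac1{4!}F_{ABCD}F^{ABCD}$. The transverse coordinates of \cite{FS} are $y/2$, and the K\"ahler metric there is $g/2$.

\medskip
It is shown in \cite{FS} that for every smooth family of K\"ahler metrics $g$, with $H=\det g$ and a suitable orientation, the fields (\ref{ansatz}) admit eight Killing spinors. The dual of $F$ is
\[
\star F=\pm\,d\big(H^{-1}\omega\wedge dvol_{\R^{1,3}}\big).
\]
Also $F\wedge F=0$, because each term of $F$ contains at least two of the three forms $dy^a$. So the second equation in (\ref{field}) holds identically. A direct calculation gives
\[
dF=\frac i4\big(\Delta_yg_{i\bar j}+H_{i\bar j}\big)\,dz^i\wedge d\bar z^j\wedge dy^{123}.
\]
When $g$ and $H$ are locally integrable, $F$ is a current, and (\ref{FS}) says that $dF=-\frac12T\wedge\delta_0(y)\,dy^{123}$. In particular, $dF=0$ away from $Z$.

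\medskip
Let $\mathcal E_{AB}$ be the difference of the two sides of the Einstein equation in (\ref{field}). Where the first two equations in (\ref{field}) hold and a Killing spinor exists, the integrability condition of Gauntlett and Pakis \cite{GP} gives $\mathcal E_{AB}\mathcal E_A{}^B=0$ for each fixed $A$. By Poincar\'e invariance, $\mathcal E$ is the sum of a multiple of $ds^2_{\R^{1,3}}$ and a tensor on the Riemannian factor. Hence $\mathcal E=0$, and all the equations (\ref{field}) hold away from $Z$.

\end{document}
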